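\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Qp{{\mathbb Q}_p}
\def\Qq{{\mathbb Q}_{p^2}}
\def\Qbar{\overline{\mathbb Q}_p}
\def\g{{\rm G}_{\Qp}}
\def\G{{\rm GL}_2(\Qp)}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\D{{\mathbb D}}
\def\T{{\mathbb T}}
\def\ii{{\mathbf i}}
\def\eps{\varepsilon}
\def\rb{\overline\rho}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{definit}{Definition}[subsection]
\newtheorem{prop}[definit]{Proposition}
\newtheorem{lem}[definit]{Lemma}
\newtheorem{thm}[definit]{Theorem}
\newtheorem{conj}[definit]{Conjecture}

\title{Semi-simplicity of Frobenius for modular forms in almost all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

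\begin{document}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Aim and contents of the paper}

\subsection{Aim of the paper}
Fix a prime $p$, an integer $N\geq 1$ prime to $p$ and an embedding $\overline\Q\hookrightarrow\Qbar$. By an \emph{eigenform} we mean a normalized cuspidal newform $f$ of weight $k\geq 2$ on $\Gamma_1(N')$, for some $N'$ dividing $N$. We write $\chi_f$ for its character and $a_p(f)$ for its $p$-th coefficient. The following problem is well known.

\begin{conj}\label{conj}
The two roots of $Y^2-a_p(f)Y+\chi_f(p)p^{k-1}$ are distinct.
\end{conj}

Equivalently, the crystalline Frobenius attached to $f$ is semi-simple, or again the Ramanujan--Deligne inequality $|a_p(f)|\leq 2p^{(k-1)/2}$ is strict. If this holds for all $f$ of weight $k$, then $U_p$ is diagonalizable on $S_k(\Gamma_1(N)\cap\Gamma_0(p))$.

Coleman and Edixhoven (\cite{CE}) proved the conjecture for $k=2$, and deduced it for $k>2$ from the Tate conjecture. Gouv\^ea (\cite{Go}), who attributes it to Ulmer, proved it for $N=1$ using congruences. It follows from the ghost theorem of Liu, Truong, Xiao and Zhao (\cite{LTXZ}, see also \cite{Wa}) when $p\geq 11$ and the residual representation of $f$ is reducible and very generic at $p$. The trace formula bounds the number of counterexamples of weight $k$ on $\Gamma_0(N)$ by $O(k/\log k)$ (\cite{MS}). For a general pair $(N,p)$, we do not know of any earlier result that excludes counterexamples in even one weight $k>2$.

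Our aim is to exclude them in almost every weight, with no hypothesis on $p$, on $N$ or on residual representations.

\begin{thm}\label{A}
The number of weights $k\leq X$ in which Conj.\ref{conj} fails for some eigenform is $O(\log^2X)$.
\end{thm}

We deduce this from a bound for the slope of \emph{every} eigenform of a given weight.

\begin{thm}\label{B}
There is a constant $C=C(N,p)$ such that, for all $X\geq 2$ and all weights $k\leq X$ with at most $C\log^2X$ exceptions, every eigenform $f$ of weight $k$ satisfies:
$$a_p(f)=0\qquad\text{or}\qquad \val(a_p(f))\leq \frac{k-1}{p+1}+C\log^2X.$$
\end{thm}

The first alternative was studied by Calegari and Sardari (\cite{CS}). They proved the next statement for $p>2$ and even weights (more generally, for odd weights $k$ as well when $(p+1)/2$ does not divide $k-1$). We settle the remaining cases.

\begin{thm}\label{C}
Only finitely many eigenforms without complex multiplication have $a_p(f)=0$.
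\end{thm}

In squarefree level, this leads to a much smaller exceptional set. Let $\log^*X$ be the number of logarithms one has to take in order to bring $X$ below $1$.

\begin{thm}\label{D}
Assume that $N$ is squarefree. The number of weights $k\leq X$ in which some eigenform with trivial character has $\val(a_p(f))\geq (k-1)/2$ is $O(\log^*X)$. In particular, Conj.\ref{conj} holds on $\Gamma_0(N)$ outside these weights.
\end{thm}

We stress that we do not prove Conj.\ref{conj} in all weights. The exceptional sets above are not shown to be finite, and our constants are not effective.

\subsection{Why large slopes?}
A double root forces $\val(a_p(f))\geq (k-1)/2$, whereas Gouv\^ea observed that slopes seldom exceed $(k-1)/(p+1)$. A crystalline representation of large slope can be treated as a perturbation of the one with $a_p=0$. This technique is due to Berger, Li and Zhu (\cite{BLZ}, see also \cite[\S10]{BB}), who perturbed Wach modules. They showed that the reduction modulo $p$ is constant for slopes $>\lfloor (k-2)/(p-1)\rfloor$. Bergdall and Levin (\cite{BL}) lowered this to $\lfloor (k-1)/p\rfloor$, and Arsovski (\cite{Ar}) reached $(k-1)/(p+1)+O(\log k)$ under some restrictions. Such results bound the slopes of modular forms only when the constant reduction is known not to occur. It does occur, for instance for $N=1$, $p=59$ and $k=16$.

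We therefore follow the perturbation to all orders, and \emph{as a function of $k$}. This function is not given by a power series in $k$: it involves quotients of binomial coefficients, whose poles are dense in $\Z_p$. However, these quotients come with exponentially small coefficients. We show that a series of this type is either zero, or else is very small at few integers. This is a $p$-adic counterpart of the quasi-analyticity of the series of Borel and Gonchar (see \cite{RS}). The $p$-adic Langlands correspondence then provides a non zero series that has to be very small at every weight containing a form of very large slope.

\subsection{Some notations and contents}
We normalize the valuation by $\val(p)=1$, and $\log_p$ is the real logarithm in base $p$. The field $E$ is a finite extension of $\Qp$, with ring of integers ${\mathcal O}_E$, which we enlarge when needed. We denote by $\eps$ the cyclotomic character of $\g$, of Hodge--Tate weight $1$, and by $\eta$ the unramified quadratic character. We always write:
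$$h=k-1=(p+1)m+e\quad(0\leq e\leq p),\qquad \delta=\frac{p-1}{p+1}.$$
For $\ii=(i_1,\dots,i_r)\in\Z^r$, we set $|\ii|=|i_1|+\cdots+|i_r|$.

In \S\ref{local}, we expand the traces of crystalline representations of large slope. In \S\ref{quasi}, we prove the quasi-analyticity of the resulting series. In \S\ref{banach}, we bound the slopes which occur in an arbitrary admissible unitary Banach representation of $\G$. In \S\ref{global}, we apply this to completed cohomology.

\section{Crystalline representations of large slope}\label{local}
In this section we turn the definition of a crystalline representation into a linear equation on an annulus, and solve this equation by a geometric series. The outcome is Th.\ref{trace}.

\subsection{Some rings of periods}
Let $A_{\rm inf}=W({\mathcal O}_{{\mathbb C}_p^\flat})$, let $\varpi=[(-p)^\flat]$, and set $\xi=p+\varpi$ and $y=\varpi/p$. For $s>0$, there is a valuation:
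$$v_s\Big(\sum_n p^n[x_n]\Big)=\min_n\big(n+s\val(x_n^\sharp)\big)$$
on $A_{\rm inf}[1/p,1/\varpi]$, and $v_s(y)=s-1$. For a closed interval $J\subset\,]0,\infty[$ with rational endpoints, let $B_J$ be the completion for $v_J=\min_{s\in J}v_s$. We set $B_s=B_{[s,s]}$ and $B=\varprojlim B_J$. The group $\g$ acts on $B_J$ by isometries, and $\varphi$ induces an isometry $B_{pJ}\simeq B_J$. A \emph{$1$-unit} of $B_J$ is an element $x$ with $v_J(x-1)>0$.

We use the following facts (see \cite{FF}, and \cite[Prop.II.2.1, Prop.II.2.5]{FS} for the third one).
\begin{enumerate}
\item[(F1)] The ring $B$ contains $\bigcap_n\varphi^n(B_{\rm cris}^+)$ and injects into each $B_J$.
\item[(F2)] If $1\in J$, then $\xi$ generates the kernel of $\theta:B_J\to{\mathbb C}_p$, and the $\xi$-adic completion of $B_J$ is $B_{\rm dR}^+$.
\item[(F3)] The map $\varphi-1:B_{[s,ps]}\to B_s$ is surjective, with kernel $\Qp$.
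\item[(F4)] The kernel of $\theta$ on $B^{\varphi^2=p}$ is a line over $\Qq$.
\end{enumerate}

\begin{lem}\label{tau}
There exist $\tau\in B$ with $\varphi^2(\tau)=p\tau$ and a Teichm\"uller element $w$ with $w^{p+1}=\varpi$ such that:\\
1) for $J\subset\,]p^{-2},p^2[$, $\tau$ is the product of $\xi$ and a unit of $B_J$;\\
2) for $J\subset\,]p^{-1},p[$, $\varphi(\tau)$ is a unit of $B_J$ and $\tau/\varphi(\tau)=(1+y)w^{-1}U$, where $U$ is a $1$-unit.
\end{lem}
\begin{proof}
The product $\tau^+=\prod_{n\geq 0}(1+\varpi^{p^{2n}}/p)$ converges in $B$, and we have $\tau^+=(1+y)\varphi^2(\tau^+)$. Since ${\mathbb C}_p^\flat$ is algebraically closed, successive approximation modulo $p^n$ gives $\tau^-=\sum_np^n[x_n]\in A_{\rm inf}$ with $x_0\neq 0$ and $\varphi^2(\tau^-)=\xi\tau^-$. Then $\tau=\tau^+\tau^-$ satisfies $\varphi^2(\tau)=p\tau$. Moreover $[x_0]^{p^2-1}=\varpi$, and we take $w=[x_0]^{p-1}$.

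We have $v_1(\tau^-)=1/(p^2-1)$, hence $v_{p^2}(\tau^-)=v_1(\xi\tau^-)=v_{p^2}([x_0])$. This means that $\val(x_n^\sharp/x_0^\sharp)\geq -n/p^2$ for all $n$. Therefore $\tau^-/[x_0]$ is a $1$-unit for $s<p^2$, and $\varphi(\tau^-)/[x_0]^p$ is a $1$-unit for $s<p$. Finally, $\varphi^2(\tau^+)$ is a $1$-unit for $s>p^{-2}$, and $\varphi(\tau^+)$ is a $1$-unit for $s>p^{-1}$. Both assertions follow, as $1+y=\xi/p$.
\end{proof}

By (F4), each $\sigma\in\g$ satisfies $\sigma(\tau)=\omega(\sigma)\tau$ with $\omega(\sigma)\in\Qq$. It is a unit because $\sigma$ is an isometry.

\subsection{The representations $V_{h,a}$}\label{reps}
Let $h\geq 1$ and $a\in E$ with $\val(a)>0$. Consider the filtered $\varphi$-module $D=Ee_1\oplus Ee_2$ with $\varphi(e_1)=e_2$ and $\varphi(e_2)=ae_2+p^he_1$, whose filtration jumps at $0$ and $h$, with ${\rm Fil}^hD=Ee_1$. It is admissible, and $W_{h,a}=\Hom_{E,\varphi,{\rm Fil}}(D,E\otimes B_{\rm cris})$ is an absolutely irreducible crystalline representation of dimension $2$. Its weights are $0$ and $h$ and its determinant is $\eps^h\eta$. Every absolutely irreducible $2$-dimensional crystalline representation with these weights is an unramified twist of some $W_{h,a}$ (\cite[Prop.3.1.1]{Br}), and $W_{h,a}\otimes\eta\simeq W_{h,-a}$.

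The periods of $D$ lie in $\bigcap_n\varphi^n(B_{\rm cris}^+)$. Evaluation at $e_1$ thus identifies $W_{h,a}$ with the space of $x\in E\otimes B$ such that:
\begin{equation}\label{period}
\varphi^2(x)-a\varphi(x)-p^hx=0\quad\text{and}\quad x\in E\otimes{\rm Fil}^hB_{\rm dR}.
\end{equation}
For example, $W_{h,0}=E\otimes\Qq\tau^h$. We fix an integer $d$ and set, for $h\equiv d\bmod 2$:
$$V_{h,a}=W_{h,a}\otimes\eps^{(d-h)/2}.$$
All the $V_{h,a}$ have the same determinant $\eps^d\eta$.

Now fix $e$. Define rational functions of $m$ by $Q_0=1$ and, for $i\geq 1$:
$$Q_i(m)=\prod_{j=1}^i\frac{pm+e+1-j}{m+j},\qquad Q_{-i}(m)=\prod_{j=1}^i\frac{m+1-j}{pm+e+j}.$$
We write $Q_\ii=Q_{i_1}\cdots Q_{i_r}$. If $m$ is a positive integer, then $Q_i(m)=\binom{h}{m+i}/\binom hm$, which vanishes for $|i|>h$. Set $b=ap^{-m}\binom hm$. Since $\val\binom hm\leq\log_ph$, we have:
\begin{equation}\label{binom}
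\begin{gathered}
\val(bQ_i(m))\geq\val(a)-m,\qquad \val(Q_i(m))\geq-\log_ph,\\
\val(b)\leq \val(a)-m+\log_ph.
\end{gathered}
\end{equation}

\subsection{An expansion of the traces}\label{expansion}
Let $s_0=2/(p+1)$ and $I=[s_0,ps_0]$. Then $I\subset\,]p^{-1},p[$ and:
\begin{equation}\label{delta}
v_{s_0}(y^{-1})=v_{ps_0}(y)=\delta.
\end{equation}
Choose $c\geq 2$ such that $v_I(U^{p^c}-1)\geq 2$. A \emph{class} consists of a value of $e$ together with a set:
$$\M=\{m\geq 1\mid m\equiv m_0\bmod (p^2-1)p^c\},$$
where $m_0\geq 1$ is such that $h_0=(p+1)m_0+e$ has the parity of $d$. Finitely many classes cover all the $h>p$ of that parity. Given a class, let $\D$ be the closed disc $\val(m-m_0)\geq c$. Let $\A$ be the Tate algebra of $\D$ over $E$, with its Gauss valuation $\val$.

\begin{thm}\label{trace}
There is a constant $C_0\geq 0$ with the following property. For each class, each $\sigma\in\g$, each $r\geq 0$ and each $\ii\in\Z^r$, there exists $A_{\sigma,\ii}\in\A$ such that:\\
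1) $\val(A_{\sigma,\ii})\geq\delta|\ii|-C_0r$, and $\val(A_{\sigma,\emptyset}-A_{\sigma,\emptyset}(m_0))\geq 1$;\\
2) for all $m\in\M$ and all $a\in\Qbar$ with $\val(a)\geq m+C_0+1$, we have:
$$\tr(\sigma\mid V_{h,a})=\sum_{r\geq 0}b^r\sum_{\ii\in\Z^r}A_{\sigma,\ii}(m)Q_\ii(m).$$
\end{thm}

By (\ref{binom}), the $V_{h,a}$ in 2) then all have the same semi-simplified reduction, namely that of $V_{h_0,0}$. The proof rests on the following lemma.

\begin{lem}\label{operator}
Let $\pr:B_I\to\Qq$ be a continuous $\Qp$-linear projection and let ${\mathcal L}:B_I^2\to B_{s_0}^2$ be the map $(g,g')\mapsto(\varphi(g)-g',\varphi(g')-g)$. There are continuous linear maps $S:B_{s_0}^2\to B_I^2$ and $S_0:\Qq\to B_I^2$ such that:
$$(g,g')=S({\mathcal L}(g,g'))+S_0(\pr(g))\quad\text{for all }(g,g')\in B_I^2.$$
Moreover $S_0(\gamma)=(\gamma,\varphi(\gamma))$.
\end{lem}
\begin{proof}
In the coordinates $g+g'$ and $g-g'$, the map ${\mathcal L}$ becomes $(\varphi-1,\varphi+1)$. Multiplication by a non zero element of $\Qq^{\varphi=-1}$ changes $\varphi+1$ into $-(\varphi-1)$. By (F3), ${\mathcal L}$ is therefore surjective, with kernel $\{(\gamma,\varphi(\gamma))\mid\gamma\in\Qq\}$. So $(g,g')\mapsto({\mathcal L}(g,g'),\pr(g))$ is a continuous bijection of Banach spaces, and its inverse is continuous.
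\end{proof}

\begin{proof}[Proof of Th.\ref{trace}]
We extend scalars to a field $E$ containing $a$, and omit it from the notation. Let $x\in W_{h,a}$ and $g=x/\tau^h$. By (F2) and Lem.\ref{tau}, $g$ lies in $B_J$ for $J=[s_0/p,p^2s_0]$. Hence $\varphi(g)$ and $\varphi^{-1}(g)$ are both defined in $B_I$. Apply $\varphi^{-1}$ to (\ref{period}), use $\varphi^{-1}(\tau)=\varphi(\tau)/p$, and divide by $\varphi(\tau)^h$. We obtain, in $B_I$:
$$\varphi(g)-\varphi^{-1}(g)=zg,\qquad z=a\Big(\frac{\tau}{\varphi(\tau)}\Big)^h=b\,w^{-e}U^h\sum_{i\in\Z}Q_i(m)y^i.$$
The last equality comes from the binomial formula and from $w^{-h}=(py)^{-m}w^{-e}$.

Write $z=z_-+z_+$, where $z_-$ collects the terms with $i<0$, and set:
$$g'=\varphi(g)-z_-g=\varphi^{-1}(g)+z_+g\in B_I.$$
Restrict the first expression to $B_{s_0}$. Restrict the second one to $B_{ps_0}$ and apply $\varphi$. This gives:
$${\mathcal L}(g,g')=Z(g,g'),\quad\text{where}\quad Z(g,g')=(z_-g,\varphi(z_+g)).$$
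We have $Z=b\sum_iQ_i(m)Z_i$, where $Z_i:B_I^2\to B_{s_0}^2$ is given by:
$$Z_i(g,g')=\begin{cases}(w^{-e}U^hy^ig,\ 0)&\text{if }i<0,\\ (0,\ \varphi(w^{-e}U^hy^ig))&\text{if }i\geq 0.\end{cases}$$
By (\ref{delta}) and $v_I(w^{-e})\geq-2$, the operator $Z_i$ has valuation at least $\delta|i|-2$. This decay in both directions is the reason for introducing $g'$.

If $C_0$ is large enough in terms of $S$, then $SZ$ has positive valuation by (\ref{binom}). Lem.\ref{operator} now gives:
$$(g,g')=\sum_{r\geq 0}(SZ)^rS_0(\pr(g)).$$
The map $x\mapsto\pr(g)$ from $W_{h,a}$ to $E\otimes\Qq$ is therefore injective, hence bijective. Since $\sigma(x)=\tau^h\omega(\sigma)^h\sigma(g)$, we obtain the formula in 2) with:
$$A_{\sigma,\ii}(m)=\eps(\sigma)^{(d-h)/2}\,\tr_{\Qq}\big(\pr\circ\,\omega(\sigma)^h\sigma\circ q\circ SZ_{i_1}\circ\cdots\circ SZ_{i_r}\circ S_0\big).$$
Here $q(g,g')=g$, and $\tr_{\Qq}$ is the trace of a $\Qp$-linear endomorphism of $\Qq$.

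This expression depends on $m$ only through $U^h$, $\omega(\sigma)^h$ and $\eps(\sigma)^{(d-h)/2}$. Each of these is the product of its value at $m_0$ and a power $t^n$. Here $t-1$ has valuation $\geq 2$, and the integer $n$ is a fixed element of $\Z_p$ times $(m-m_0)/p^c$. The series $t^n=\sum_j\binom nj(t-1)^j$ converges on $\D$, and it is congruent to $1$ modulo $p$. Hence $A_{\sigma,\ii}\in\A$. For $r\geq 1$, the bound in 1) follows from the bound for the $Z_i$, after increasing $C_0$. For $r=0$, the endomorphism is $\gamma\mapsto\omega(\sigma)^h\sigma(\gamma)$. It preserves the ring of integers of $\Qq$, and 1) follows as well.
\end{proof}

\section{A quasi-analytic class of functions}\label{quasi}
This section is pure $p$-adic analysis. We fix a class, an integer $r\geq 0$ and a formal sum:
$$\Phi=\sum_{\ii\in\Z^r}A_\ii Q_\ii,\qquad A_\ii\in\A,\quad \val(A_\ii)\geq\delta|\ii|-C_1.$$
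For $u\in\M$, the sum $\Phi(u)$ has finitely many non zero terms. Implied constants may depend on $\Phi$ but not on $u$. Our aim is the following result.

\begin{thm}\label{qa}
Assume that $\Phi$ is not identically zero on $\M$. For $X\geq 2$, we have $\val(\Phi(u))\leq O(\log^2X)$ for all $u\in\M\cap[1,X]$, with $O(\log^2X)$ exceptions.
\end{thm}

\subsection{Valuations on discs}
For $u\in\M$ and a real number $s\geq c$, let $v_{u,s}$ be the Gauss valuation of the disc $\val(m-u)\geq s$, extended to ${\rm Frac}(\A)$. Note that $v_{u,c}$ does not depend on $u$. If $0\neq A\in\A$, then $s\mapsto v_{u,s}(A)$ is continuous, concave and piecewise affine. Its left (resp. right) derivative at $s$ is the number of zeros of $A$ in the closed (resp. open) disc.

Let $\Phi_n$ be the sum of the terms with $|\ii|\leq n$, and set:
$$P_n=\prod_{j=1}^n\big((m+j)(pm+e+j)\big)^r,\qquad G_n=P_n\Phi_n\in\A.$$
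The roots of $P_n$ lie in $\Qp$. For an integer $t\geq c$, at most $2r(np^{-t}+1)$ of them lie in the disc $\val(m-u)\geq t$. Moreover $v_{u,s}(P_n)$ is affine on $[t,t+1]$, so that $v_{u,s}(\Phi_n)$ is concave there.

\begin{lem}\label{tail}
There is a constant $C_2$ such that $v_{u,s}(\Phi_{n'}-\Phi_n)\geq\delta n/2-C_2s$ for all $u\in\M$, $s\geq c$ and $n'\geq n$.
\end{lem}
\begin{proof}
Let $t\geq c$ be an integer and let $j$ run through $|i|$ consecutive integers. Then:
$$\sum_jv_{u,t}(m+j)=\sum_j\min(t,\val(u+j))=\sum_{l=1}^t\#\{j\mid p^l\text{ divides }u+j\}.$$
This differs from $|i|\sum_{l=1}^tp^{-l}$ by at most $t$. In the same way, $\sum_jv_{u,t}(pm+j)$ differs from $|i|\sum_{l=1}^{t+1}p^{-l}$ by at most $t+1$. Hence $v_{u,t}(Q_i)\geq-|i|p^{-t-1}-2t-1$. The function $v_{u,s}(Q_i)$ is affine between consecutive integers, and $p^{-c-1}\leq\delta/2$. We get $v_{u,s}(Q_i)\geq-\delta|i|/2-2s-3$ for all $s\geq c$, and the lemma follows.
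\end{proof}

We may thus define $\nu_u(s)=\lim_nv_{u,s}(\Phi_n)\in{\mathbb R}\cup\{+\infty\}$. By Lem.\ref{tail} and continuity, we have:
\begin{equation}\label{stable}
\text{if }\nu_u(s)<\delta n/2-C_2s,\text{ then }\nu_u(s')=v_{u,s'}(\Phi_n)\text{ for all $s'$ near }s.
\end{equation}
We write $\nu(c)$ for the common value of the $\nu_u(c)$.

\begin{lem}\label{zero}
If $\nu(c)=+\infty$, then $\Phi(u)=0$ for all $u\in\M$.
\end{lem}
\begin{proof}
Assume that $\nu_u(t)=+\infty$ for an integer $t\geq c$. By concavity, $\nu_u=+\infty$ on $[t,t+1[$. By (\ref{stable}), $\nu_u(t+1)=+\infty$ too. So $\nu_u$ is infinite everywhere, and Lem.\ref{tail} gives $v_{u,t}(\Phi_n)\geq\delta n/2-C_2t$ for all $t$ and $n$.

Fix an integer $t\geq c$ with $2rp^{-t}<\delta/2$, and let $h=(p+1)u+e$. Counting multiples of $p^l$ for $l>t$ as above, we find:
$$\val(P_n(u))-v_{u,t}(P_n)\leq 2r\big(np^{-t}+\log_p(h+n)\big).$$
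Since $\val(G_n(u))\geq v_{u,t}(G_n)$, it follows that $\val(\Phi_n(u))\to+\infty$. But $\Phi_n(u)=\Phi(u)$ for large $n$.
\end{proof}

\subsection{Growth of the valuations}
We now assume that $\Phi$ is not identically zero on $\M$, so that $\nu(c)$ is finite. Fix $n_0$ with $\nu(c)<\delta n_0/2-C_2c$, and let $z_0$ be the number of zeros of $G_{n_0}$ in $\D$.

\begin{prop}\label{growth}
We have $\nu_u(t)\leq O(t^2)$ for all integers $t\geq c$, uniformly in $u\in\M$.
\end{prop}
\begin{proof}
If $\nu_u(t)$ is finite, then $\nu_u$ has a right derivative $\nu'_u(t)$ at $t$ by (\ref{stable}). For $t=c$, it is at most $z_0$. By concavity on $[t,t+1]$, we have:
$$\nu_u(t+1)\leq\nu_u(t)+\nu'_u(t),$$
and the left derivative at $t+1$ is at most $\nu'_u(t)$. In particular, all the $\nu_u(t)$ are finite.

Let $n\geq 0$ be the least integer with $\nu_u(t+1)<\delta n/2-C_2(t+1)$. Near $t+1$, we have $\nu_u(s)=v_{u,s}(G_n)-v_{u,s}(P_n)$. The derivative can therefore increase at $t+1$ by at most the number of roots of $P_n$ in the corresponding closed disc. This gives:
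$$\nu'_u(t+1)\leq\nu'_u(t)+2r(np^{-t-1}+1).$$
Set $K_t=\max(1,\nu'_u(c),\dots,\nu'_u(t))$. Then $\nu_u(t+1)\leq\nu(c)+tK_t$, so that $n=O(tK_t)$. Hence:
$$K_{t+1}\leq\big(1+O(tp^{-t})\big)K_t+2r.$$
Since $\sum_ttp^{-t}$ converges, we get $K_t=O(t)$, and then $\nu_u(t)\leq O(t^2)$.
\end{proof}

\begin{proof}[Proof of Th.\ref{qa}]
Let $t\geq c$ be the least integer with $p^t>X$. The discs $\val(m-u)\geq t$, for $u\in\M\cap[1,X]$, are pairwise disjoint. By (\ref{binom}), for these $u$ we have:
$$\val(\Phi(u)-\Phi_n(u))\geq\delta n-O(t).$$
By Prop.\ref{growth} and (\ref{stable}), we can thus choose $n\geq n_0$ with $n=O(t^2)$ such that, for all these $u$:
$$v_{u,t}(\Phi_n)=\nu_u(t)<\val(\Phi(u)-\Phi_n(u)).$$

The function $G_n-(P_n/P_{n_0})G_{n_0}$ has larger Gauss valuation than $(P_n/P_{n_0})G_{n_0}$, by Lem.\ref{tail} and the choice of $n_0$. So $G_n$ and $(P_n/P_{n_0})G_{n_0}$ have the same number of zeros in $\D$, and this number is at most $2rn+z_0=O(t^2)$. We discard the $u$ whose disc contains a zero of $G_n$.

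For the other $u$, we have $\val(G_n(u))=v_{u,t}(G_n)$, while $\val(P_n(u))\geq v_{u,t}(P_n)$. Hence $\val(\Phi_n(u))\leq\nu_u(t)$, and finally $\val(\Phi(u))=\val(\Phi_n(u))\leq O(t^2)$.
\end{proof}

\section{Slopes in Banach representations of $\G$}\label{banach}
Let $\Pi$ be an admissible unitary $E$-Banach representation of $\G$ with a central character $\zeta$. In this section we prove the analogue of Th.\ref{B} for $\Pi$. Embeddings into $\Pi$, and eigenspaces of $\Pi$, are taken after a finite extension of scalars.

\begin{definit}
Let $h\geq 1$ and $a\in\Qbar$. We say that $(h,a)$ \emph{occurs} in $\Pi$ if $\Pi$ contains a representation $\pi_0=\pi\otimes\Sym^{h-1}\otimes\det^j$, where $j\in\Z$ and $\pi$ is an irreducible unramified principal series whose Satake parameters satisfy $(\alpha+\beta)^2/\alpha\beta=-a^2/p^h$.
\end{definit}

For a given $h$, only finitely many pairs $(h,a)$ occur. Indeed, $j$ is determined by $\zeta$, the space $\Hom_{{\rm GL}_2(\Z_p)}(\Sym^{h-1}\otimes\det^j,\Pi)$ has finite dimension by admissibility, and $\pi$ is determined by a system of Hecke eigenvalues in this space.

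\begin{thm}\label{main}
There is a constant $C$ such that, for all $X\geq 2$ and all $h\leq X$ with at most $C\log^2X$ exceptions, every $a\neq 0$ for which $(h,a)$ occurs in $\Pi$ satisfies:
$$\val(a)\leq\frac h{p+1}+C\log^2X.$$
\end{thm}

We may assume that some pair occurs, and we may twist $\Pi$ by an unramified unitary character. We then have $\zeta\eps=\eps^d\eta$ for an integer $d$, and every $h$ which occurs has the parity of $d$. This is the $d$ that we use in \S\ref{reps}.

\subsection{Review of the $p$-adic Langlands correspondence}
Let $\rb$ be a semi-simple $2$-dimensional residual representation of $\g$ with determinant $\overline{\zeta\eps}$. Let $R_{\rb}$ be the universal deformation ring of its pseudo-character, with determinant $\zeta\eps$. It is a complete local noetherian ${\mathcal O}_E$-algebra, topologically generated by the values $T(\sigma)$ of the universal trace (\cite{Ch}).

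The following theorem holds for every $p$. Parts 1) and 2) are due to Pa\v{s}k\=unas (\cite{Pa}) and to Pa\v{s}k\=unas and Tung (\cite[Th.1.2, Th.1.3 and \S6]{PT}). Part 3) is \cite[Th.1.3]{CDP}.

\begin{thm}\label{llc}
For $E$ large enough, $\Pi$ is a finite direct sum of closed subrepresentations $\Pi_{\rb}$. The ring $R_{\rb}$ acts on the unit ball of $\Pi_{\rb}$, through the centre of its ring of continuous $\G$-endomorphisms. Moreover:\\
1) This endomorphism ring acts faithfully on a finitely generated $R_{\rb}$-module $M_{\rb}$. For a point $x:R_{\rb}\to\Qbar$, the eigenspace $\Pi_{\rb}[x]$ has finite length, and it is non zero if and only if $x$ lies in the support of $M_{\rb}$.\\
2) If $x$ is reducible, the absolutely irreducible subquotients of $\Pi_{\rb}[x]$ are ordinary, that is, subquotients of the continuous parabolic induction of a unitary character. If $x$ is the trace of an absolutely irreducible $V$, they are isomorphic to the representation $\Pi(V)$ which corresponds to $V$.\\
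3) $\Pi(V)$ has non zero locally algebraic vectors if and only if $V$ is de Rham with distinct weights $j<j+h$. These vectors then form the representation $\pi(V)\otimes\Sym^{h-1}\otimes\det^j$, where $\pi(V)$ is attached to the Weil--Deligne representation of $V$ by the generic local Langlands correspondence.
\end{thm}

Here $M_{\rb}$ is the module of homomorphisms from a projective generator of the block of $\rb$ to the dual of the unit ball. It is finitely generated over the endomorphism ring of this generator because $\Pi$ is admissible, and that ring is finite over $R_{\rb}$ by \cite[Th.1.3]{PT}. From now on, we identify a representation of $\g$ with the point defined by its trace.

\begin{prop}\label{support}
Let $h\equiv d\bmod 2$ and $\val(a)>0$.\\
1) Assume that $(h,a)$ occurs in $\Pi$, through $\pi_0$. If $\pi_0$ embeds in $\Pi_{\rb}[x]$, then $x=V_{h,a}$ or $x=V_{h,-a}$. In particular, one of these two points lies in the support of some $M_{\rb}$.\\
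2) If $V_{h,a}$ lies in the support of $M_{\rb}$ and $a^2\neq-(p+1)^2p^{h-1}$, then $(h,a)$ occurs in $\Pi$.
\end{prop}
\begin{proof}
1) Since $\pi_0$ is irreducible and $\Pi_{\rb}[x]$ has finite length, $\pi_0$ embeds in an absolutely irreducible subquotient $\Pi'$.

Suppose that $\Pi'$ is ordinary. It is neither a character nor a twist of the continuous Steinberg representation, since the locally algebraic vectors of those contain no irreducible principal series. So $\Pi'$ is a full parabolic induction. Evaluation at $1$ gives a non zero map, equivariant for the Borel subgroup, from $\pi_0$ to a unitary character. This map factors through the tensor product of the Jacquet module of $\pi$ and the lowest weight line of $\Sym^{h-1}\otimes\det^j$. There, ${\rm diag}(p,p^{-1})$ has eigenvalues $(\alpha/\beta)^{\pm1}p^{-h}$. Hence $\val(\alpha/\beta)=\pm h$, which gives $\val(a)=0$, a contradiction.

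Thus $\Pi'=\Pi(V)$, where $V$ has trace $x$. By Th.\ref{llc}, $V$ is crystalline, its weights differ by $h$, and its Frobenius eigenvalues have ratio $\alpha/\beta$. Since $\det V=\eps^d\eta$, the classification in \S\ref{reps} gives $V\simeq V_{h,\pm a}$.

For the last assertion, one of the spaces $\Hom_{\G}(\pi_0,\Pi_{\rb})$ is non zero. It has finite dimension, so it contains an eigenvector for $R_{\rb}$.

2) The eigenspace contains $\Pi(V_{h,a})$, and the condition on $a$ says that the unramified principal series $\pi(V_{h,a})$ is irreducible.
\end{proof}

\subsection{Proof of Th.\ref{main}}\label{proofmain}
It suffices to treat one class $\M$. We may ignore the pairs with $\val(a)<m+C_0+1$. The remaining $V_{h,a}$ are points of a single ring $R=R_{\rb}$, by Th.\ref{trace}.

By Prop.\ref{support}, only finitely many of the $V_{h_0,a}$ lie in the support of $M_{\rb}$. Choose $a_0\in E$ with $\val(a_0)\geq m_0+C_0+1$ such that $V_{h_0,a_0}$ does not. As $M_{\rb}$ is finitely generated, there exists $F\in R$ such that:
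\begin{equation}\label{F}
F\cdot M_{\rb}=0\quad\text{and}\quad F(V_{h_0,a_0})\neq 0.
\end{equation}

Write $F$ as a power series over ${\mathcal O}_E$ in finitely many elements $T(\sigma)-A_{\sigma,\emptyset}(m_0)$, and substitute the expansions of Th.\ref{trace}. The estimate $\val(A_\ii)\geq\delta|\ii|-C_0r$ is preserved by sums and by products of such expansions. In a product of $n$ of them, a term of degree $r$ in $b$ involves at least $n-r$ factors of degree $0$, and each of these has valuation $\geq 1$. The substitution therefore converges in $\A$, coefficient by coefficient. For $m\in\M$ and $\val(a)\geq m+C_0+1$, we obtain:
\begin{equation}\label{series}
F(V_{h,a})=\sum_{r\geq 0}b^r\Phi_r(m),\qquad\val(b^r\Phi_r(m))\geq r(\val(a)-m-C_0),
\end{equation}
where each $\Phi_r$ is a sum of the type studied in \S\ref{quasi}. The inequality, which comes from (\ref{binom}), also justifies the rearrangement.

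By (\ref{F}), some $\Phi_r$ is not identically zero on $\M$. Take $r$ minimal. Assume that $(h,a)$ occurs and that $a\neq 0$. Changing the sign of $a$ if necessary, we have $F(V_{h,a})=0$ by Prop.\ref{support}. So (\ref{series}) gives:
$$r\val(b)+\val(\Phi_r(m))\geq(r+1)(\val(a)-m-C_0).$$
Using $\val(b)\leq\val(a)-m+\log_ph$, we deduce:
\begin{equation}\label{final}
\val(a)\leq m+\val(\Phi_r(m))+r\log_ph+(r+1)C_0.
\end{equation}
Since $m\leq h/(p+1)$, the theorem follows from Th.\ref{qa}.\qed

\section{Back to modular forms}\label{global}
We now prove the four theorems of the introduction, by taking for $\Pi$ a part of the completed cohomology of modular curves.

\subsection{Slopes and semi-simplicity}\label{completed}
Let $\widetilde H^1$ be the completed cohomology of tame level $\Gamma_1(N)$, with coefficients in $E$. It is an admissible unitary representation of $\G$, with a commuting action of the completed Hecke algebra $\T$ away from $Np$.

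By a theorem of Emerton (\cite[Th.7.4.2]{Em}), its locally algebraic vectors are given by the classical cohomology with algebraic coefficients. In particular, if $f$ is an eigenform of weight $k$ and $j\in\Z$, then $\widetilde H^1$ contains $\pi_0=\pi\otimes\Sym^{k-2}\otimes\det^j$, where $\pi$ is an unramified twist of the local component of $f$ at $p$. The algebra $\T$ acts on this $\pi_0$ through a point whose Galois representation is a twist of $\rho_f$.

We choose $j$ so that $k-2+2j\in\{0,1\}$. The central character $\zeta$ of $\pi_0$ is then trivial or the identity on $\Z_p^\times$. Moreover $\zeta(p)$ is a root of unity whose order divides that of $(\Z/N\Z)^\times$, because $\Q^\times$ acts trivially. So $\zeta$ belongs to a finite set. The pair $(k-1,a)$ occurs in the eigenspace $\widetilde H^1[\zeta]$, where $a^2=-a_p(f)^2/\chi_f(p)$.

\begin{proof}[Proof of Th.\ref{B}]
Apply Th.\ref{main} to the finitely many $\widetilde H^1[\zeta]$.
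\end{proof}

\begin{proof}[Proof of Th.\ref{A}]
A double root gives $a_p(f)^2=4\chi_f(p)p^{k-1}$. Hence $a_p(f)\neq 0$ and $\val(a_p(f))\geq(k-1)/2$. We have $\frac12-\frac1{p+1}\geq\frac16$. So a weight $k\leq X$ in which this happens is either exceptional in Th.\ref{B}, or at most $1+6C\log^2X$.
\end{proof}

\subsection{Eigenforms with $a_p=0$}
For Th.\ref{C}, we follow the strategy of Ghate and Vatsal (\cite{GV}) and of Calegari and Sardari (\cite{CS}), which is to find many forms of weight one in a family. The restrictions in \cite{CS} come from modularity lifting theorems. We replace those by Th.\ref{llc} and by the following result of Pan (\cite[Th.1.0.4]{Pan}, together with \cite{PT} for $p=2,3$).

Recall that $\T$ carries a $2$-dimensional pseudo-character of ${\rm G}_\Q$, unramified outside $Np$. Each point $\lambda:\T\to\Qbar$ thus has a semi-simple representation $\rho_\lambda$. The set of the $\rho_\lambda$ is stable under twisting by continuous characters of ${\rm Gal}(\Q(\mu_{p^\infty})/\Q)$.

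\begin{thm}[Pan]\label{pan}
If $\rho_\lambda$ is irreducible and its restriction to $\g$ is Hodge--Tate of weights $0,0$, then $\rho_\lambda$ comes from a classical form of weight one. In particular, it has finite image.
\end{thm}

\begin{proof}[Proof of Th.\ref{C}]
Suppose that there are infinitely many such eigenforms. Passing to a subset, we may assume that they have distinct weights, the same $\zeta$ and the same class $\M$. Let $\Pi$ be $\widetilde H^1[\zeta]$, twisted as in \S\ref{banach}, and let $\rb$ and $R$ be as in \S\ref{proofmain}.

Let $\T'$ be the algebra generated by $R$ and $\T$ in the endomorphisms of the unit ball of $\Pi_{\rb}$. It is commutative, and finite over $R$ by Th.\ref{llc}. By \S\ref{completed} and Prop.\ref{support}, each of our forms $f$ gives a point $\lambda_f$ of $\T'$. Its restriction to $R$ is $V_{h,0}$, and its restriction to $\T$ corresponds to a twist of $\rho_f$. Let ${\rm Spec}\,A$ be an irreducible component of the Zariski closure of these points, containing infinitely many of them. Then $A$ is a domain of dimension $\geq 2$, finite over $R$, and the $\lambda_f$ that lie on it are dense.

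The restriction of $\rho_f$ to $\g$ is a twist of $V_{h,0}$ (\cite{Sc}). By density, for each $\sigma\in\g$, the global pseudo-character and the local one give the same value of $\tr(\sigma)^2/\det(\sigma)$ in $A$.

Let $\omega'$ be the conjugate of the character $\omega$ of ${\rm G}_{\Qq}$, so that $\omega\omega'=\eps$, and let $\kappa=\omega/\omega'$. By \S\ref{reps}:
$$V_{h,0}=\Ind(\theta_0\kappa^{(h-h_0)/2}),\qquad\theta_0=\omega^{h_0}\eps^{(d-h_0)/2}.$$
The image $\Delta$ of $\kappa$ is the product of $\Z_p$ and a finite group, and $(h-h_0)/2$ kills this finite group. Let $\Lambda={\mathcal O}_E[[\Delta/\Delta_{\rm tors}]]$, with its tautological character $\Theta$ of ${\rm G}_{\Qq}$. The $V_{h,0}$ are then specializations of $\Ind(\theta_0\Theta)$, whose trace defines a map $R\to\Lambda$.

Let $\Lambda_0$ be the image of this map. Each $\theta_0\Theta(\sigma)$ is a root of a monic quadratic polynomial over $\Lambda_0$. So $\Lambda$ is finite over $\Lambda_0$, which is a domain of dimension $2$. By density, $R\to A$ factors through $\Lambda_0$. Comparing dimensions, we see that $\Lambda_0\to A$ is finite and injective. Hence $\dim A=2$ and every point of $\Lambda_0$ lifts to $A$.

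There are infinitely many $\Qbar$-points of $\Lambda$ at which $\kappa^{h_0}\Theta^2$ has finite order $>5$. Lift their images in ${\rm Spec}\,\Lambda_0$ to points $\lambda$ of $A$. The character $\kappa^{h_0}\Theta^2$ is the ratio of $\theta_0\Theta$ and its conjugate. The equality of the values of $\tr^2/\det$ thus shows that the adjoint of $\rho_\lambda|_{\g}$ has the same semi-simplification as $1\oplus\eta\oplus\Ind(\kappa^{h_0}\Theta^2)$. The last summand is irreducible. Therefore $\rho_\lambda|_{\g}$ is irreducible, and its projective image is finite and contains an element of order $>5$.

In particular, the Sen operator of $\rho_\lambda$ is a scalar. A twist of $\rho_\lambda$ by a character of ${\rm Gal}(\Q(\mu_{p^\infty})/\Q)$ is then Hodge--Tate of weights $0,0$. By Th.\ref{pan}, the projective image of $\rho_\lambda$ is finite. It is not cyclic and it contains an element of order $>5$, so it is dihedral. Thus $\rho_\lambda$ is induced from a quadratic field unramified outside $Np$.

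One such field $K$ occurs for infinitely many $\lambda$. These points are dense in ${\rm Spec}\,A$, because $\dim A=2$. So the global trace vanishes in $A$ outside ${\rm G}_K$. The forms $f$ that lie on $A$ therefore have complex multiplication by $K$, a contradiction.
\end{proof}

\subsection{Squarefree levels}
When only finitely many pairs $(h,0)$ occur, one can take $r=0$ in \S\ref{proofmain}, and the series $\Phi_0$ is analytic. This gives our last result.

\begin{proof}[Proof of Th.\ref{D}]
We use the completed cohomology of tame level $\Gamma_0(N)$. By Emerton's theorem, a pair $(h,0)$ which occurs in $\widetilde H^1[\zeta]$ comes from a newform with trivial character and $a_p=0$; it cannot come from an Eisenstein series, as those have slope $0$. At every prime, the local component of such a newform is an unramified principal series or an unramified twist of the Steinberg representation. Neither is invariant under a ramified quadratic twist, so the newform does not have complex multiplication. By Th.\ref{C}, only finitely many pairs $(h,0)$ occur.

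In each class, we can therefore choose $m_0$ such that $V_{h_0,0}$ is not in the support of $M_{\rb}$ (Prop.\ref{support}), and take $a_0=0$ in (\ref{F}). Then $\Phi_0$ is a non zero element of $\A$. If $m$ is large and $(h,a)$ occurs with $\val(a)\geq h/2$, then (\ref{series}) gives $\val(\Phi_0(m))\geq h/6-C_0$.

By the Weierstrass preparation theorem, there are a constant $c'>0$ and finitely many $\mu_1,\dots,\mu_n\in\Qbar$ such that every such large $m$ satisfies $\val(m-\mu_i)\geq c'm$ for some $i$. If $m<m'$ do so for the same $i$, then $\val(m'-m)\geq c'm$, whence $m'\geq p^{c'm}$. So each $i$ accounts for $O(\log^*X)$ weights up to $X$.
\end{proof}

\end{document}
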